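# The exact range of block rigidity for proper holomorphic maps between type I bounded symmetric domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p,q\ge2$. We determine all pairs $(p',q')$ for which every proper holomorphic map $D_{p,q}\to D_{p',q'}$ has the block form $\operatorname{diag}(z,h(z))$, up to automorphisms and transposition. The result is local and assumes no boundary regularity. It contains the theorems of Kim–Zaitsev and Chan and the type I case of the theorem of Kim–Mok–Seo, and it proves a conjecture of Chan. We also find the smallest domains of types I, II and III into which $D_{p,q}$ maps properly, and we sharpen the Kim–Zaitsev theorem on CR maps between boundary orbits.

## 1. Introduction

Let $D_{p,q}$ be the domain of complex $p\times q$ matrices of operator norm less than $1$. Throughout, $p,q\ge 2$. A map into $D_{p',q'}$ has **block form** if, after composition with an automorphism of $D_{p',q'}$, it is
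$$z\mapsto \begin{pmatrix}z&0\\0&h(z)\end{pmatrix}\qquad\text{or}\qquad z\mapsto \begin{pmatrix}z^\top&0\\0&h(z)\end{pmatrix}.$$
The block $h$ may have no rows or no columns. Mok asked whether proper holomorphic maps must have such a form (see [KZ]).

### Known results

Assume $p\ge q$.

- Tsai [Ts] proved that proper maps are totally geodesic if $\min(p',q')\le q$.
- Kim and Zaitsev [KZ, Theorem 1.1] proved block form if $p'<2p-1$ and $q'<p$. Their maps need only be defined near a smooth boundary point, but must be smooth up to the boundary.
- Chan [Ch], building on Ng [Ng], proved block form for all proper maps if $q'<\min(2q-1,p)$. He conjectured that the conclusion of Kim and Zaitsev also holds for all proper maps [Ch, Conjecture 1].
- Kim, Mok and Seo [KMS] proved block form for all proper maps if $\min(p',q')<2q-1$.
- Seo [Se] constructed generalized Whitney maps $D_{p,q}\to D_{2p-1,2q-1}$ that do not have block form.

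To my knowledge these are the best results on this question. Gao's recent gap theorem [Ga] concerns a different class, namely maps that preserve Shilov boundaries.

### New results

Let $U\subset\mathbb C^{p\times q}$ be an open set that meets $\partial D_{p,q}$, with $\Omega=U\cap D_{p,q}$ connected. A holomorphic map $f:\Omega\to D_{p',q'}$ is **locally proper** if $\|f(z)\|\to1$ whenever $z$ tends to a point of $U\cap\partial D_{p,q}$. No extension to the boundary is assumed. Pairs of integers are compared componentwise.

**Theorem A.** *The following are equivalent.*

1. *None of these three inequalities holds:*
$$(p',q')\ge(2p-1,2q-1),\quad (p',q')\ge(p+q-1,p+q-1),\quad (p',q')\ge(2q-1,2p-1).$$
2. *Every locally proper map into $D_{p',q'}$ has block form.*
3. *Every proper holomorphic map $D_{p,q}\to D_{p',q'}$ has block form.*

For $p\ge q$ and $p'\ge q'$, condition 1 reads
$$q'<2q-1,\qquad\text{or}\qquad p'<2p-1\ \text{ and }\ q'<p+q-1 .$$
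Thus we remove the smoothness hypothesis of [KZ] and replace $q'<p$ by the optimal bound $q'<p+q-1$. When $q'<p$ the block $z^\top$ does not fit, so Chan's conjecture follows.

For example, consider maps $D_{5,2}\to D_{8,q'}$. The earlier results give block form for $q'=2$, and for $q'=3,4$ under smoothness. By Theorem A it holds for all proper maps exactly when $q'\le5$.

The middle threshold comes from a map that I have not found in the literature. If $z_1$ is the first row of $z$ and $z'$ consists of the other rows, it is
$$z\longmapsto\begin{pmatrix}z_1^\top z_1&z'^\top\\ z'&0\end{pmatrix}\in D_{p+q-1,\,p+q-1}.\tag{1.1}$$

Let $D^{II}_d$ and $D^{III}_d$ be the sets of skew-symmetric and symmetric matrices in $D_{d,d}$.

**Theorem B.** *A proper (or locally proper) holomorphic map from $D_{p,q}$ exists*

- *into $D_{p',q'}$ if and only if $(p',q')\ge(p,q)$ or $(p',q')\ge(q,p)$;*
- *into $D^{III}_d$ if and only if $d\ge p+q-1$;*
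- *into $D^{II}_d$ if and only if $d\ge p+q$.*

The first statement answers [Ch, Problem 1]. For type III targets, [KMS] proves nonexistence when $d<2\min(p,q)-1$. Maps from type I to type II are left open there.

Let $S_{p,q,r}\subset\partial D_{p,q}$ be the orbit on which $\dim\ker(I-z^*z)=r$. A CR map is **transversal** if it sends tangent vectors outside the complex tangent space to vectors outside the complex tangent space. We call $(m',n')$ **small for** $(m,n)$ if it is not $\ge$ any of
$$(2m,2n),\qquad(m+n,m+n),\qquad(2n,2m).$$
Condition 1 of Theorem A says that $(p'-1,q'-1)$ is small for $(p-1,q-1)$.

**Theorem C.** *Let $1\le r<\min(p,q)$, and let $f$ be a transversal $C^1$ CR map from a connected open subset of $S_{p,q,r}$ into $S_{p',q',r'}$. Suppose $(p'-r',q'-r')$ is small for $(p-r,q-r)$. Then $r'\ge r$, and after an automorphism of the target*
$$f(z)=\operatorname{diag}(z,I_{r'-r},h(z))\quad\text{or}\quad f(z)=\operatorname{diag}(z^\top,I_{r'-r},h(z)),\qquad\|h\|<1 .$$
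*For every value of $(p'-r',q'-r')$ that is not small, the conclusion fails for some transversal map with $r'=2r$.*

Theorem 1.3 of [KZ] is the case where $f$ is smooth, $p\ge q$, $p'-r'<2(p-r)$ and $q'-r'<p-r$.

### Method and tools

To each boundary face we attach the null space of its image, and we study the first two derivatives of this assignment. The use of Fatou boundary values on faces and of rational moduli maps is due to Mok and Tsai [MT], and was developed in [Ts, Ng, KMS]. We replace their global extension argument by a local one, modelled on the iteration of Segre varieties [BER]. Signature counts related to Lemma 1 appear in [BH, KZ, Ga]. Step 2 of Proposition 2 is a form of the Gauss equation argument of Webster [We] and Huang [Hu].

Besides standard function theory, we use three classical theorems.

- **(E1)** [BP] Suppose the convex hull of the image of the Levi form of a smooth generic submanifold at a point is the whole normal space. Then $C^1$ CR functions near that point extend holomorphically to a neighbourhood of it.
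- **(E2)** [Ta, CM] A local biholomorphism of $\mathbb P^d$, $d\ge2$, that carries an open piece of a nondegenerate real hyperquadric into another one is projective linear.
- **(E3)** [Oc] Let $r\ge2$ and $d>2r$. A biholomorphism between connected open subsets of $Gr(r,\mathbb C^d)$ whose differential preserves tangent vectors of rank one is induced by a linear map.

## 2. Preliminaries

Hermitian forms are linear in the first variable, and $(\cdot,\cdot)$ is the standard inner product. Give $W=\mathbb C^q\oplus\mathbb C^p$ the form $|y|^2-|x|^2$, of signature $(p,q)$. Define $W'$ likewise.

We identify a matrix $z$ with its graph $V=\{(x,zx)\}$. Then $V^\perp=\{(z^*y,y)\}$, and $\overline{D_{p,q}}$ is the set of negative semidefinite $q$-planes.

**(F1)** For $V\in\overline{D_{p,q}}$, the radical $N=\operatorname{rad}V=V\cap V^\perp$ is the set of null vectors of $V$, and also of $V^\perp$. The space $N^\perp/N$ is the orthogonal sum of the negative definite space $V/N$ and the positive definite space $V^\perp/N$. The orbit $S_{p,q,r}$ is given by $\dim N=r$.

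**(F2)** The antilinear map $\kappa(x,y)=(\bar y,\bar x)$, onto the space of signature $(q,p)$, satisfies $\langle\kappa u,\kappa v\rangle=-\overline{\langle u,v\rangle}$. It carries $V^\perp$ to the graph of $z^\top$. We use the same letter on $W'$.

**(F3)** If $F$ is a holomorphic map from a connected manifold into $\overline{D_{p',q'}}$, then $\operatorname{rad}F$ is constant. Indeed, suppose $Fx=y$ with $|x|=|y|$ at one point. By the maximum principle $(Fx,y)$ is constant, so $Fx=y$ everywhere.

**(F4)** Let $\iota:W\to W'$ be a linear isometric embedding, and let $N_0\subset\iota(W)^\perp$ be isotropic of dimension $l$. Suppose $V$ is the graph of $z$, and $F\in\overline{D_{p',q'}}$ satisfies
$$\iota V+N_0\subset F,\qquad \iota (V^\perp)\subset F^\perp .\tag{2.1}$$
Then an automorphism depending only on $\iota$ and $N_0$ takes $F$ to a matrix $\operatorname{diag}(z,I_l,h)$.

To see this, use Witt's theorem to make $\iota$ the inclusion of the first coordinates and $N_0$ the graph of $I_l$ in the next ones. Then (2.1) and $N_0\subset F^\perp$ prescribe the first two block columns and block rows.

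### A nilpotent group

Fix $1\le r<\min(p,q)$ and put $m=p-r$, $n=q-r$. Write $W=\mathbb C^r\oplus E\oplus\mathbb C^r$, where $E$ has signature $(m,n)$ and
$$\langle(c,\zeta,d),(c',\zeta',d')\rangle=(c,d')+\langle\zeta,\zeta'\rangle+(d,c').$$
Let $L_0$ be the first summand, and let $D(E)$ be the set of negative definite $n$-planes in $E$. For $T\in D(E)$, the complement $T^\perp$ is taken in $E$. Any given point of $S_{p,q,r}$ has the form $L_0\oplus T_0$ for a suitable decomposition.

Let $G$ be the complex group of block matrices
$$g(u,v,w)=\begin{pmatrix}I&0&0\\u&I&0\\w&v&I\end{pmatrix}.$$
The isometries in $G$ form the real form
$$G_{\mathbb R}=\{v=-u^*,\ w+w^*+u^*u=0\},$$
where adjoints refer to the given forms. Open subsets of $G_{\mathbb R}$ are uniqueness sets for holomorphic functions.

Elements of the Lie algebra of $G$ act as left-invariant holomorphic vector fields on $G$, and as complex vector fields on $G_{\mathbb R}$. For $\xi\in E$ and row vectors $t,s\in\mathbb C^r$, define the following elements, each with a single nonzero block:

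- $X^t_\xi$ has $u=\xi t$;
- its conjugate $\bar X^t_\xi$ has $v=-(\xi t)^*$;
- $Z^{ts}$ has $w=s^*t$.

The $Z$'s span the centre. The $X$'s commute with each other, as do the $\bar X$'s, and
$$[X^t_\xi,\bar X^s_\eta]=\langle\xi,\eta\rangle Z^{ts}.\tag{2.2}$$
In particular, a subbundle of a trivial bundle on $G_{\mathbb R}$ that is stable under all $X$ and $\bar X$ is locally constant. When $r=1$ we take $t=s=1$ and omit them.

For $T\in D(E)$ put
$$V(g,T)=g(L_0\oplus T),\qquad \mathfrak a_T=\operatorname{span}\{X^t_\xi,\ \bar X^t_\eta:\ \xi\in T,\ \eta\in T^\perp,\ t\in\mathbb C^r\}.$$
The map $V$ is a holomorphic submersion into $Gr(q,W)$. For $g\in G_{\mathbb R}$, the plane $V(g,T)$ lies in $S_{p,q,r}$ and has radical $gL_0$. Since $\mathfrak a_T$ preserves $L_0\oplus T$,
$$V(g\exp Y,T)=V(g,T)\qquad(Y\in\mathfrak a_T).\tag{2.3}$$

**(F5)** Let $\mathcal T\subset D(E)$ be open and nonempty. The unions of the spaces $T$, and of the spaces $T^\perp$, over $T\in\mathcal T$ have interior points. A polynomial in $(\xi,\bar\eta)$ that vanishes on $T\times T^\perp$ for every $T\in\mathcal T$ is divisible by $\langle\xi,\eta\rangle$.

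Indeed, $GL(E)$ acts transitively on pairs consisting of a nonzero vector and a nonzero covector annihilating it. So the sets $T\times T^\perp$ cover an open piece of the quadric $\langle\xi,\eta\rangle=0$. This quadric is irreducible because $\dim E\ge2$.

## 3. Admissible bundles

Let $O\subset G_{\mathbb R}$ be open and connected. Let $N\subset O\times W'$ be a $C^1$ bundle of isotropic $k$-planes, with $k\ge1$.

We call $N$ **admissible** if there are a dense set $O_*\subset O$ and a nonempty open set $\mathcal T\subset D(E)$ with the following property. For each $(g,T)\in O_*\times\mathcal T$ there is $F=F(g,T)\in\overline{D_{p',q'}}$ with radical $N_g$ such that
$$Y_1\cdots Y_j\,\nu(g)\in F,\qquad \bar Y_1\cdots\bar Y_j\,\nu(g)\in F^\perp\tag{3.1}$$
for $j=1,2$, all $Y_i\in\mathfrak a_T$, and all local $C^j$ sections $\nu$ of $N$.

We call $N$ **transversal** if, at every point, the sesquilinear form $\langle Z\nu,\mu\rangle$ on $N$ is nonzero for every nonzero central element $Z$.

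Both properties pass from $N$ to $\kappa N$, with $F$ replaced by $F^\top$.

**Lemma 1.** *Let $N$ be admissible. The derivatives $X^t_\xi\nu$ and $\bar X^t_\xi\nu$ of its sections lie in $N^\perp$, and so define linear maps*
$$A(\xi\otimes t\otimes\nu)=X^t_\xi\nu,\qquad B(\bar\xi\otimes\bar t\otimes\nu)=\bar X^t_\xi\nu$$
*with values in $N^\perp/N$. There are continuous positive semidefinite Hermitian forms $a,b$ on $\mathbb C^r\otimes N$ such that*
$$\langle X^t_\xi\nu,X^s_\eta\mu\rangle=\langle\xi,\eta\rangle\,a(t\otimes\nu,s\otimes\mu),\tag{3.2}$$
$$\langle\bar X^t_\xi\nu,\bar X^s_\eta\mu\rangle=-\langle\eta,\xi\rangle\,b(\bar t\otimes\nu,\bar s\otimes\mu),\tag{3.3}$$
$$\langle X^t_\xi\nu,\bar X^t_\eta\mu\rangle=0,\tag{3.4}$$
$$\langle Z^{ts}\nu,\mu\rangle=a(t\otimes\nu,s\otimes\mu)+b(\bar s\otimes\nu,\bar t\otimes\mu).\tag{3.5}$$
*At points of $O_*$, the map $A$ vanishes on $E\otimes\ker a$, and $B$ vanishes on $\bar E\otimes\ker b$.*

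*Proof.* By continuity it suffices to verify the assertions on $O_*$. For $\xi\in T$ and $\eta\in T^\perp$, condition (3.1) gives
$$X^t_\xi\nu,\ \bar X^t_\eta\nu\in F,\qquad X^t_\eta\nu,\ \bar X^t_\xi\nu\in F^\perp .\tag{3.6}$$
Since $E=T\oplus T^\perp$, all the derivatives in question lie in $N^\perp$.

By (3.6), the left sides of (3.2) and (3.3) vanish on $T\times T^\perp$. So (F5) gives these identities with Hermitian forms $a,b$. The signs of the form on $F$ and $F^\perp$ show that $a,b\ge0$.

Let $\omega\in\ker a$, and let $\xi$ lie in $T$ or in $T^\perp$. Then $A(\xi\otimes\omega)$ is a null vector of the definite space $F/N$ or $F^\perp/N$, so it is zero. The same argument applies to $B$.

For smooth $W'$-valued functions $\nu,\mu$ and vector fields $Y,Y'$ we have
$$Y\langle Y'\nu,\mu\rangle-Y'\langle Y\nu,\mu\rangle=\langle[Y,Y']\nu,\mu\rangle+\langle Y'\nu,\bar Y\mu\rangle-\langle Y\nu,\bar Y'\mu\rangle .$$
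By approximation, this holds for $C^1$ functions in the sense of distributions. The left side vanishes if $\nu,\mu$ are sections of $N$ and $Y,Y'$ are among the $X$'s and $\bar X$'s.

Taking $Y=X^t_\xi$ and $Y'=\bar X^s_\eta$ gives (3.5). Taking $Y=X^t_\xi$ and $Y'=X^t_\eta$ shows that the left side of (3.4) is a symmetric complex bilinear form in $(\xi,\eta)$. By (3.6) this form vanishes for $\xi=\eta\in T$. These vectors fill an open set as $T$ varies, so the form is zero. ∎

Let $\alpha=\operatorname{rank}a$ and $\beta=\operatorname{rank}b$. The form on $N^\perp/N$ has signature $(m',n')=(p'-k,q'-k)$. Its pullbacks by $A$ and $B$ have signatures $\alpha(m,n)$ and $\beta(n,m)$. If $r=1$, the two images are orthogonal by (3.4). Hence
$$(p'-k,q'-k)\ge\alpha\,(m,n)+\beta\,(n,m)\qquad(r=1).\tag{3.7}$$

## 4. Rigidity of admissible bundles

**Proposition 2.** *Let $N$ be admissible and transversal, and suppose $(m',n')$ is small for $(m,n)$. After replacing $N$ by $\kappa N$ if necessary, near any point of $O$ we have*
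$$N_g=\iota(gL_0)\oplus N_0 .$$
*Here $\iota:W\to W'$ is a fixed linear isometric embedding, and $N_0\subset\iota(W)^\perp$ is a fixed isotropic subspace.*

*Proof.* Smallness gives $\alpha,\beta\le1$.

Suppose $a$ and $b$ are both nonzero at some point. For $t$ outside two proper subspaces, $a$ is nonzero on $t\otimes N$ and $b$ is nonzero on $\bar t\otimes N$. Then (3.2)–(3.4) give $(m',n')\ge(m+n,m+n)$, which is excluded. By transversality and (3.5), $a$ and $b$ do not both vanish at any point.

Since $O$ is connected, one of the two forms vanishes identically and the other has rank one everywhere. Passing to $\kappa N$ interchanges $\alpha$ and $\beta$, so we may assume $b=0$.

By Lemma 1 and density, $B=0$. Thus $N$ is stable under all $\bar X$. The map $g\mapsto gL_0$ identifies $G_{\mathbb R}$ with the generic quadric
$$\mathcal Q=\{(u,w):w+w^*+u^*u=0\}\subset Gr(r,W),$$
whose $(0,1)$ vector fields are spanned by the $\bar X$'s. So $N$ is a CR map from an open piece of $\mathcal Q$ to $Gr(k,W')$.

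The Levi form $u\mapsto u^*u$ takes all values $\pm t^*t$, because $E$ is indefinite. By (E1), locally $N_g=\Phi(gL_0)$ with $\Phi$ holomorphic. In particular, $N$ is smooth and has local frames killed by all $\bar X$. From now on we work locally.

Since $a$ has rank one, we can write $a(t\otimes\nu,s\otimes\mu)=\ell_t(\nu)\overline{\ell_s(\mu)}$, where $\ell:N\to\mathbb C^r$ is a smooth bundle map and $\ell_t=t\ell$. The map $\ell$ is onto: if $\ell_t=0$ with $t\neq0$, then $Z^{tt}$ violates transversality. By Lemma 1 and density,
$$X^t_\xi\nu\equiv\ell_t(\nu)\,J\xi\pmod N,\tag{4.1}$$
where $J:E\to N^\perp$ is a smooth family of isometric embeddings.

**Step 1: $N_0=\ker\ell$ is constant.** Let $\nu$ be a section with $\ell_t(\nu)=0$. By (2.2) and (4.1),
$$\langle\xi,\eta\rangle Z^{ts}\nu\equiv\ell_t(\bar X^s_\eta\nu)\,J\xi\pmod N .$$
Choosing $0\ne\xi\perp\eta$ gives $\ell_t(\bar X^s_\eta\nu)=0$. It follows that $Z^{ts}\nu\in N$, and that $N_0$ is stable under all $\bar X$.

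The bilinear map $(t,\nu)\mapsto Z^{ts}\nu \bmod N$ thus vanishes whenever $t\ell(\nu)=0$. It is therefore a multiple of this pairing:
$$Z^{ts}\nu\equiv\ell_t(\nu)\,J'(s^*)\pmod N,\tag{4.2}$$
for a smooth family of linear maps $J':\mathbb C^r\to W'$. By (3.5),
$$\langle J'(s^*),\mu\rangle=\overline{\ell_s(\mu)}\qquad(\mu\in N).\tag{4.3}$$

Now let $\nu$ be a section of $N_0$. Its $X$-derivatives lie in $N$. Since the $X$'s commute,
$$\ell_t(X^s_\eta\nu)\,J\xi\equiv\ell_s(X^t_\xi\nu)\,J\eta\pmod N .$$
Choosing $\xi$ independent of $\eta$ gives $X^s_\eta\nu\in N_0$. Hence $N_0$ is constant.

Replace $W'$, $N$ and $F$ by $N_0^\perp/N_0$, $N/N_0$ and $F/N_0$. This preserves the hypotheses and the pair $(m',n')$. An isometric embedding into $N_0^\perp/N_0$ lifts to one into $N_0^\perp$. So we may assume that $\ell$ is an isomorphism.

**Step 2: $P=N\oplus JE$ is stable under all $X$.** By (4.1),
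$$\ell_s(\nu)\,X^t_\xi(J\eta)\equiv X^t_\xi X^s_\eta\nu\equiv\ell_t(\nu)\,X^s_\eta(J\xi)\pmod P .$$
If $r\ge2$, then for given $t$ we can choose $s,\nu$ with $\ell_t(\nu)=0$ and $\ell_s(\nu)=1$. This proves the claim in that case.

Let $r=1$. Take $\ell(\nu)=1$ and work at a point of $O_*$. Let $R$ be the orthogonal complement of $JE$ in $N^\perp/N$. It has signature $(m'-m,n'-n)$. By (3.6),
$$F/N=JT\oplus R_T^-,\qquad F^\perp/N=J(T^\perp)\oplus R_T^+,$$
where $R_T^-,R_T^+\subset R$ are mutually orthogonal, and are negative and positive definite respectively.

By (3.1), $X_\xi X_\xi\nu\in N^\perp$ for an open set of $\xi$. Hence $X_\xi X_\eta\nu\in N^\perp$ for all $\xi,\eta$. Let $\Pi(\xi,\eta)$ be its component in $R$. This is a symmetric bilinear map, and (3.1) gives
$$\Pi(T,T)\subset R_T^-,\qquad\Pi(T^\perp,T^\perp)\subset R_T^+ .$$
By (F5) there is a Hermitian form $H$ on $E$ with
$$\langle\Pi(\xi,\xi),\Pi(\eta,\eta)\rangle=\langle\xi,\eta\rangle H(\xi,\eta).\tag{4.4}$$

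Suppose $\Pi\ne0$. Then $\Pi(\xi,\xi)\neq0$ for some $\xi\in T\in\mathcal T$. Since $R_T^-$ is definite, $H$ is nonzero on $T$. By (F5), $H$ is then also nonzero on $T_1^\perp$ for some $T_1\in\mathcal T$.

Let $S$ be $T$ or $T_1^\perp$. The signs in (4.4) show that $H\ge0$ on $S$. Choose a basis $e_j$ of $S$ with
$$\langle e_i,e_j\rangle=\pm\delta_{ij},\qquad H(e_i,e_j)=h_j\delta_{ij},\qquad h_j\ge0,\quad h_1>0 .$$
On $S$, the right side of (4.4) is $\pm\sum_{i,j}h_j\,\xi_i\xi_j\overline{\eta_i\eta_j}$. Comparing coefficients shows that the $\dim S$ vectors $\Pi(e_1,e_j)$ are mutually orthogonal and non-null, with the same sign as $S$.

Using both choices of $S$, we get $(m'-m,n'-n)\ge(m,n)$. This contradicts smallness. So $\Pi=0$ on $O_*$, and the claim follows by continuity.

**Step 3: $W_0=P+J'\mathbb C^r$ is constant.** By (4.3), $J'\mathbb C^r$ is perfectly paired with $N$. So $W_0$ is a bundle of nondegenerate subspaces of signature $(p,q)$. It is spanned by the sections $\nu$, $X^t_\xi\nu$ and $Z^{ts}\nu$, where $\nu$ runs over a frame of $N$ killed by all $\bar X$. We have
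$$\bar X^s_\eta X^t_\xi\nu=-\langle\xi,\eta\rangle Z^{ts}\nu,$$
and every $\bar X$ kills $Z^{ts}\nu$. So $W_0$ is stable under all $\bar X$.

By Step 2, it remains to show that $X^{t'}_\zeta Z^{ts}\nu\in W_0$. Choose $\eta\perp\zeta$ and $\xi$ with $\langle\xi,\eta\rangle=1$. Then
$$X^{t'}_\zeta Z^{ts}\nu=-\bar X^s_\eta\big(X^{t'}_\zeta X^t_\xi\nu\big).$$
The expression in parentheses is a section of $P$, so the right side lies in $W_0$.

**Step 4: $\Phi$ is linear.** By Step 3 and the identity principle, $\Phi$ takes values in $Gr(r,W_0)$. Use $g$ to identify the tangent space of $Gr(r,W)$ at $gL_0$ with $\operatorname{Hom}(\mathbb C^r,E\oplus\mathbb C^r)$. By (4.1) and (4.2),
$$d\Phi(\phi)=(J\oplus J')\circ\phi\circ\ell\in\operatorname{Hom}(N,W_0/N).$$
So along $\mathcal Q$ the differential is invertible and preserves vectors of rank one. The second property is a holomorphic condition, and therefore holds near $\mathcal Q$ as well.

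By (E2) if $r=1$, and by (E3) if $r\ge2$, the map $\Phi$ is induced by a linear isomorphism $\iota:W\to W_0$. The pullback of the form by $\iota$ vanishes on an open piece of the null cone of $W$. It is therefore a nonzero real multiple of the form on $W$. The multiple is positive by (3.2), applied to the sections $g\mapsto\iota(gc)$ with $c\in L_0$. Rescaling $\iota$ finishes the proof. ∎

## 5. Locally proper maps give admissible bundles

In this section $r=1$ and $f:\Omega\to D_{p',q'}$ is locally proper. We make no assumption on $(p',q')$.

**Lemma 3.** *Let $(\xi_j)$ and $(\eta_j)$ be bases of $E$, and put $\mathcal Y=\{X_{\xi_j},\bar X_{\eta_j}\}$. Let $\psi$ be holomorphic on a ball $\mathcal B\subset G$. Suppose the germ $\tau\mapsto\psi(g\exp\tau Y)$ at $0$ is rational for all $g\in\mathcal B$ and $Y\in\mathcal Y$. Then $\psi$ is rational.*

*Proof.* We use Kronecker's criterion. A series $\sum c_j\tau^j$ over a field is rational if and only if, for some $d$, all minors of order $d+1$ of $(c_{i+j})_{i\ge0,\ 0\le j\le d}$ vanish.

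Let $\mathcal M$ be the fraction field of $\mathcal O(\mathcal B)$. Let $\mathcal R$ be the set of $\chi\in\mathcal O(\mathcal B)$ such that
$$\chi(g\exp\tau Y)=\sum_j\frac{(Y^j\chi)(g)}{j!}\,\tau^j$$
is a rational series over $\mathcal M$ for each $Y\in\mathcal Y$. By Baire's theorem and the identity principle, one $d$ in the criterion works for $\psi$ at all points $g$. So $\psi\in\mathcal R$.

The set $\mathcal R$ is a ring containing the polynomials. Right-invariant vector fields commute with $Y$ and are derivations of $\mathcal M$, so they preserve $\mathcal R$. Left-invariant fields are polynomial combinations of right-invariant ones, so they preserve $\mathcal R$ too.

Fix $o\in\mathcal B$. Call a polynomial map $\Gamma:\mathbb C^l\to G$ with $\Gamma(0)=o$ *good* if the germ $\chi\circ\Gamma$ is rational for every $\chi\in\mathcal R$. The constant map is good.

If $\Gamma$ is good and $Y\in\mathcal Y$, then $(\sigma,\tau)\mapsto\Gamma(\sigma)\exp\tau Y$ is good. Indeed, the coefficients $(Y^j\chi)\circ\Gamma/j!$ lie in $\mathbb C(\sigma)$ and satisfy Kronecker's criterion.

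By induction, the map
$$(\tau,v,u)\mapsto o\;g(\tau\xi_1,0,0)\,g(0,v,0)\,g(u,0,0)=o\;g(u+\tau\xi_1,\,v,\,vu)$$
is good. It is birational onto $G$, so $\psi$ is rational. ∎

### The moduli maps

The orbit $S_{p,q,1}$ is dense in the boundary, so we may assume $L_0\oplus T_0\in U$. For $\xi\in E$ and $\lambda\in\mathbb C$ put
$$\gamma(\xi,\lambda)=g\big(\xi,\,-\xi^*,\,i\lambda-\tfrac12\langle\xi,\xi\rangle\big).$$
For real $\lambda$ this parametrizes $G_{\mathbb R}$. For $g=\gamma(\xi,\lambda)\in G_{\mathbb R}$ write
$$g_\varepsilon=\gamma(\xi,\lambda+i\varepsilon)=g\exp(-\varepsilon Z).$$
The plane $V(g_\varepsilon,T)=g\big(\mathbb C(1,0,-\varepsilon)\oplus T\big)$ is negative definite for $\varepsilon>0$.

Choose a ball $E_0\subset E$ and a disc $\Delta\subset\mathbb C$, both centred at $0$, and a coordinate polydisc $\mathcal T\Subset D(E)$ centred at $T_0$, such that
$$V(\gamma(E_0\times\Delta),\overline{\mathcal T})\subset U .$$
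Let $\Delta^+$ be the open upper half of $\Delta$. Let $\mathcal W$ be the component of the open set $\{g\in G:V(g,\overline{\mathcal T})\subset\Omega\}$ that contains $\gamma(E_0\times\Delta^+)$.

On $\mathcal W\times\mathcal T$, expand in the coordinates of $T$:
$$\varphi(g,T):=f(V(g,T))=\sum_I f_I(g)\,T^I .$$
Each $f_I$ is a bounded holomorphic matrix function. Put
$$K(g)=\bigcap_T\varphi(g,T)=\{(x,f_0(g)x):f_I(g)x=0\text{ for all }I\ne0\},\qquad K'(g)=\bigcap_T\varphi(g,T)^\perp .$$
By (F2), $\kappa K'$ is the space $K$ attached to $f^\top$.

Stack the matrices $f_I$, $I\neq0$, and choose a minor of maximal order that is not identically zero. An empty minor counts as $1$. Do the same for $f^\top$, and let $\delta$ be the product of the two minors. Then $\delta$ is bounded and holomorphic on $\mathcal W$. On $\{\delta\neq0\}$, both $K$ and $\kappa K'$ are holomorphic maps to Grassmannians.

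**Lemma 4.** *These two maps extend to rational maps on $G$.*

*Proof.* Fix $g$ with $\delta(g)\ne0$, a plane $T_1\in\mathcal T$, and $Y\in\mathfrak a_{T_1}$. The matrix of $V(g\exp\tau Y,T)$ is rational in $(\tau,T)$. By (2.3), its value $V_1$ at $T=T_1$ does not depend on $\tau$.

By the chain rule, the Taylor coefficients at $T_1$ of $T\mapsto\varphi(g\exp\tau Y,T)$ involve $f$ only through its derivatives at the fixed point $V_1$. They are therefore rational in $\tau$. The space $K(g\exp\tau Y)$ is obtained from them by solving linear equations, so it is rational in $\tau$.

By (F5), we can choose the bases in Lemma 3 so that each element of $\mathcal Y$ lies in some $\mathfrak a_{T_1}$. Now apply Lemma 3 to the affine coordinates of $K$ on a small ball. The same argument applies to $f^\top$. ∎

From now on $K$ and $K'$ denote the extensions. By continuity,
$$K(g)\subset\varphi(g,T),\qquad K'(g)\subset\varphi(g,T)^\perp\tag{5.1}$$
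at all $g\in\mathcal W$ where they are regular.

Choose a connected open set $O\subset\gamma(E_0\times(\Delta\cap\mathbb R))$ on which $K$ and $K'$ are regular and $\dim(K\cap K')$ is constant. Then $N=K\cap K'$ is a real-analytic bundle on $O$.

**Proposition 5.** *The bundle $N$ is nonzero, isotropic and admissible, and $a+b$ is positive definite. In particular, $N$ is transversal.*

*Proof.* **Boundary values.** For a dense set of $\xi\in E_0$, the function $\delta(\gamma(\xi,\cdot))$ is not identically zero on $\Delta^+$. Otherwise $\delta$ would vanish on an open piece of a translate of $G_{\mathbb R}$.

By the theorems of Fatou and of F. and M. Riesz, there is therefore a dense set $O_*\subset O$ with the following property. For $g\in O_*$, all $f_I(g_\varepsilon)$ converge as $\varepsilon\downarrow0$, and $\lim\delta(g_\varepsilon)\ne0$.

Fix such a $g$. By Montel's theorem, $\varphi(g_\varepsilon,\cdot)$ converges to a holomorphic map $F(g,\cdot)$ on $\mathcal T$. Local properness gives $\|F(g,T)\|=1$. By (F3), the radical of $F(g,T)$ is nonzero and independent of $T$.

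Taking limits in (5.1) gives $K(g)\subset\bigcap_TF(g,T)$. The chosen minor has a nonzero limit, so the right side has dimension at most $\dim K(g)$. Hence equality holds. Similarly $K'(g)=\bigcap_TF(g,T)^\perp$. Thus $N_g=\operatorname{rad}F(g,T)$. By density, $N$ is nonzero and isotropic on all of $O$.

**Admissibility.** Let $\mu=(x,y)$ be a holomorphic section of $K$ near $g\in O_*$. On $\mathcal W$ we have $y=\varphi(\cdot,T)\,x$. By (2.3), the matrix $\varphi(\cdot,T)$ is killed by $\mathfrak a_T$. Hence
$$Y_1\cdots Y_j\,\mu(g_\varepsilon)\in\varphi(g_\varepsilon,T)\qquad(Y_i\in\mathfrak a_T).$$
In the limit, $Y_1\cdots Y_j\,\mu(g)\in F(g,T)$.

A $C^j$ section of $N$ is a combination of such sections $\mu$ with $C^j$ coefficients. The Leibniz rule gives the first half of (3.1). The second half is the same statement for $f^\top$.

**Positivity.** Let $g=\gamma(\xi,\lambda_0)\in O$. For unit vectors $e,e'$, the function
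$$\lambda\mapsto1-\operatorname{Re}\big(\varphi(\gamma(\xi,\lambda),T_0)e,\,e'\big)$$
is positive and harmonic on $\Delta^+$. Apply Harnack's inequality on a disc in $\Delta^+$ tangent to $\mathbb R$ at $\lambda_0$. The values at its centre have a positive lower bound independent of $e,e'$. We obtain $c>0$ with
$$1-\|\varphi(g_\varepsilon,T_0)\|\ge c\,\varepsilon$$
for small $\varepsilon>0$.

Let $\nu$ be a real-analytic section of $N$ with $\nu(g)\ne0$. Its holomorphic extension is a section of $K$, so $\nu(g_\varepsilon)=(x_\varepsilon,\varphi(g_\varepsilon,T_0)x_\varepsilon)$ with $x_\varepsilon\to x_0\ne0$. Therefore
$$\langle\nu(g_\varepsilon),\nu(g_\varepsilon)\rangle\le-c'\varepsilon$$
for some $c'>0$. Differentiating at $\varepsilon=0$ gives $\operatorname{Re}\langle Z\nu,\nu\rangle>0$. By (3.5), $a+b$ is positive definite. ∎

## 6. Proofs of Theorems A and B

### Theorem A: 1 implies 2

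Let $N$ be the bundle of Proposition 5. Its rank $k$ is at least $1$, so $(p'-k,q'-k)$ is small for $(p-1,q-1)$. Apply Proposition 2, replacing $f$ by $f^\top$ if necessary. With $e=(1,0,0)$, we obtain $\iota(ge)\in K(g)\cap K'(g)$ on an open subset of $G_{\mathbb R}$.

Put $\hat g=(g^*)^{-1}$. This is the antiholomorphic involution of $G$ that fixes $G_{\mathbb R}$. By Lemma 4 and the identity principle, $\iota(ge)\in K(g)$ and $\iota(\hat ge)\in K'(g)$ wherever $K$ and $K'$ are regular. By (5.1) and continuity,
$$\iota(ge)\in f(V(g,T)),\qquad\iota(\hat ge)\in f(V(g,T))^\perp\qquad\text{on }\mathcal W\times\mathcal T .$$

In the first relation, replace $g$ by $g\exp X_\xi$ with small $\xi\in T$. In the second, replace $g$ by $g\exp\bar X_\eta$ with small $\eta\in T^\perp$. By (2.3), the plane $V=V(g,T)$ does not change. The two vectors become $\iota g(e+\xi)$ and $\iota\hat g(e+\eta)$. Since $V^\perp=\hat g(L_0\oplus T^\perp)$, we conclude that
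$$\iota V\subset f(V),\qquad\iota(V^\perp)\subset f(V)^\perp .$$

These planes $V$ fill an open subset of $\Omega$. By (F4), $f$ has block form on that subset. By the identity principle, it has block form on all of $\Omega$.

Clearly 2 implies 3.

### Theorem A: 3 implies 1

Let $A$ be a matrix with first row $A_1$ and remaining rows $A'$. Let $B$ be a matrix with first column $B^1$ and remaining columns $B'$. Put
$$A\star B=\begin{pmatrix}B^1A_1&B'\\A'&0\end{pmatrix}.$$
For a vector $(x,x')$, set $\tilde x=(A_1x,x')$. Then
$$|(x,x')|^2-|(A\star B)(x,x')|^2=\big(|x|^2-|Ax|^2\big)+\big(|\tilde x|^2-|B\tilde x|^2\big).\tag{6.1}$$
The vectors $(x,x')$ correspond bijectively to the pairs $(x,\tilde x)$ that satisfy the single equation $\tilde x_1=(Ax)_1$.

By (6.1), $\|A\star B\|<1$ if $\|A\|,\|B\|<1$. If $\|A\|=\|B\|=1$, let $x$ and $\tilde x$ be unit vectors at which these norms are attained. Some nonzero pair $(cx,d\tilde x)$ satisfies the equation, so $\|A\star B\|=1$. Therefore
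$$z\star z:D_{p,q}\to D_{2p-1,2q-1},\qquad z\star z^\top:D_{p,q}\to D_{p+q-1,p+q-1}$$
are proper polynomial maps. The first is a generalized Whitney map of the kind found by Seo. The second is (1.1).

Let $f$ be either map, padded with any number of zero rows and columns. Suppose $f$ has block form, even allowing automorphisms of the source. By continuity, there is then a fixed injective linear or antilinear map $W\to W'$ that sends $\operatorname{rad}z$ into $\operatorname{rad}f(z)$ for every boundary point $z$.

Take $z=yx^*$, where $0<\varepsilon<1$ and
$$x=(\varepsilon,\sqrt{1-\varepsilon^2},0,\dots,0)^\top,\qquad y=(\varepsilon e^{i\theta},\sqrt{1-\varepsilon^2},0,\dots,0)^\top .$$
Then $\operatorname{rad}z=\mathbb C(x,y)$. As $\varepsilon\to0$, this line has a limit independent of $\theta$.

By (6.1), $\operatorname{rad}f(z)$ is also a line. It corresponds to the pair $(x,e^{i\theta}x)$ for $z\star z$, and to the pair $(x,e^{2i\theta}\bar y)$ for $z\star z^\top$. In both cases its limit depends on $\theta$. This is a contradiction.

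So statement 3 fails whenever one of the first two inequalities in condition 1 holds. Transposing $z\star z$ handles the third inequality. ∎

### Theorem B

Existence follows by padding with zeros the maps $z$, $z^\top$, (1.1) and $\begin{pmatrix}0&z\\-z^\top&0\end{pmatrix}$.

Conversely, let $f$ be locally proper. Proposition 5 and (3.7) give
$$p'\ge k+\alpha(p-1)+\beta(q-1),\qquad q'\ge k+\alpha(q-1)+\beta(p-1),\tag{6.2}$$
with $\alpha+\beta\ge k\ge1$. This proves the statement for type I targets.

Now let $p'=q'=d$ and $f^\top=\sigma f$, where $\sigma=\pm1$. The antilinear map $j(x,y)=(\bar y,\sigma\bar x)$ satisfies
$$j^2=\sigma,\qquad\langle ju,jv\rangle=-\overline{\langle u,v\rangle}.$$
It interchanges $F(g,T)$ and $F(g,T)^\perp$, so it preserves $N$.

Since $\bar X_\xi(j\nu)=j(X_\xi\nu)$, equations (3.2) and (3.3) give $b(j\nu,j\nu)=a(\nu,\nu)$. Thus $\alpha=\beta\ge1$, and (6.2) gives $d\ge k+p+q-2\ge p+q-1$.

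If $\sigma=-1$, then $j$ is a quaternionic structure on $N$. So $k$ is even, and $d\ge p+q$. ∎

## 7. Proof of Theorem C

Write a given point of the domain of $f$ as $L_0\oplus T_0$. Let $O\subset G_{\mathbb R}$ and $\mathcal T\subset D(E)$ be small connected neighbourhoods of the identity and of $T_0$. The planes $V(g,T)$ with $(g,T)\in O\times\mathcal T$ fill a neighbourhood of the point in $S_{p,q,r}$. Put $F(g,T)=f(V(g,T))$.

**Admissibility.** The matrix entries of $V(g,T)$ are holomorphic in $T$, and by (2.3) they are killed by $\mathfrak a_T$. Since $f$ is CR, the same holds for $F(g,T)$. By (F3), $N_g=\operatorname{rad}F(g,T)$ does not depend on $T$. It is a $C^1$ bundle of rank $r'$.

A section $\nu=(x,y)$ satisfies $y=Fx$ and $x=F^*y$. Differentiate the first equation along $\mathfrak a_T$ and the second along $\bar{\mathfrak a}_T$, once or twice. This gives (3.1) with $O_*=O$.

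**Transversality.** A real tangent vector $Y$ to a boundary orbit is complex tangent exactly when $\langle Y\nu,\mu\rangle=0$ for all sections $\nu,\mu$ of the bundle of radicals; see [KZ, §2.2].

Let $Z\ne0$ be a real central element with block $w$. For the sections $gc$ and $gc'$ of the source radical we have $\langle Z(gc),gc'\rangle=(wc,c')$. So $Z$ is not complex tangent. Since $f$ is transversal, the form $\langle Z\nu,\mu\rangle$ on $N$ is nonzero.

This form is skew-Hermitian for real $Z$ and depends complex linearly on $Z$. It is therefore nonzero for every nonzero complex central $Z$. So $N$ is transversal.

**Conclusion.** Transposing $f$ if necessary, Proposition 2 gives $N_g=\iota(gL_0)\oplus N_0$ locally, with $\dim N_0=r'-r$. Apply (3.6) to the sections $\iota(gc)$, $c\in L_0$. This gives $\iota(gT)\subset F$ and $\iota(gT^\perp)\subset F^\perp$. So (2.1) holds with $F=f(V)$ for all $V$ near the given point.

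The data in (2.1) are determined by the map $\operatorname{rad}V\mapsto\operatorname{rad}f(V)$ on any small open set:

- transposition is needed exactly when this map is anti-CR rather than CR;
- $N_0$ is the intersection of its values;
- it determines $\iota$ modulo $N_0$ up to a scalar.

So the data agree on overlaps, and (2.1) holds on the whole connected domain. Now (F4) gives the stated form. We have $\|h\|<1$ because the radical of $f(z)$ has dimension exactly $r'$.

**Sharpness.** Pad the maps $\operatorname{diag}(z,z)$, $\operatorname{diag}(z,z^\top)$ and $\operatorname{diag}(z^\top,z^\top)$ with zeros. These are transversal CR maps with $r'=2r$, and they realize every pair $(p'-r',q'-r')$ that is not small. The radicals of their values on an open set have no common nonzero vector. So none of them can have a constant block $I_r$. ∎
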